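\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\y}{\mathbf y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A characterization of hyperplanes and helicoids\\ in heat conductors of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let heat diffuse in $\R^N$, starting from temperature 0 on an open set and temperature 1 on its complement. Assume that the interface is uniformly of class $C^2$, or only that it satisfies a uniform two-sided ball condition. We prove that the interface keeps a constant temperature if and only if it is a hyperplane, a family of equally spaced parallel hyperplanes, or the product of a helicoid with $\R^{N-3}$. For such interfaces, this extends Nitsche's solution of Cimmino's problem from $\R^3$ to every dimension.
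\end{abstract}

\section{Introduction}

Let $\Omega$ be an open set in $\R^N$, $N\ge2$, with nonempty boundary. Neither $\Omega$ nor $\partial\Omega$ is required to be connected. Write $\mathcal X_E$ for the characteristic function of a set $E$, and let $u$ be the bounded solution of
\begin{equation}\label{cauchy}
u_t=\Delta u\ \text{ in }\R^N\times(0,\infty),\qquad u=\mathcal X_{\R^N\setminus\Omega}\ \text{ on }\R^N\times\{0\}.
\end{equation}
We ask for which $\Omega$ there is a constant $k$ such that
\begin{equation}\label{const}
u=k\quad\text{on }\partial\Omega\times(0,\infty).
\end{equation}

Condition \eqref{const} holds with $k=1/2$ whenever each point of $\partial\Omega$ is fixed by an isometry that exchanges the two sides of $\partial\Omega$. Reflections do this for $\{x_N=0\}$ and for $\{x_N\in\Z\}$. Half-turns about the rulings do it for the helicoid
\[
\mathcal H=\{x\in\R^3: x_2\cos x_3=x_1\sin x_3\},
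\]
and hence for $\mathcal H\times\R^{N-3}$. We call any hypersurface similar to $\mathcal H\times\R^{N-3}$ a \emph{helicoid cylinder}.

Our aim is to prove that there are no other uniformly regular examples. We say that $\Omega$ satisfies the \emph{uniform ball condition} if, for some $r_0>0$, each point of $\partial\Omega$ lies on the boundaries of two open balls of radius $r_0$, one in $\Omega$ and the other in $\R^N\setminus\overline\Omega$. This is the case when $\partial\Omega$ is uniformly of class $C^2$.

\begin{theorem}\label{main}
Let $N\ge2$ and let $\Omega$ satisfy the uniform ball condition. The solution of \eqref{cauchy} satisfies \eqref{const} for some $k$ if and only if, up to a similarity, $\partial\Omega$ is one of
\begin{equation}\label{list}
\{x_N=0\},\qquad \{x_N\in\Z\},\qquad \mathcal H\times\R^{N-3}\quad(N\ge3).
\end{equation}
\end{theorem}

Cavallina, Sakaguchi and Udagawa \cite[Theorem 1.1]{CSU} studied \eqref{const} when the two sides have different conductivities, and proved that a connected interface uniformly of class $C^6$ must be a hyperplane. For equal conductivities they obtained the classification for $N\le3$, but only minimality for $N\ge4$ \cite[Theorem 1.2]{CSU}. Theorem \ref{main} settles this remaining case in their class of uniformly regular interfaces.

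For equal conductivities the question goes back to Cimmino \cite{Ci}, who asked which surfaces bisect the balls centered on them. Its link with heat conduction is due to Magnanini, Prajapat and Sakaguchi \cite{MPS}. Nitsche \cite{Ni} proved that in $\R^3$ the only solutions are the plane and the helicoid. Bisterzo and Savo \cite{BS} treated the three-dimensional space forms, and Menezes, Nelli and Ruviaro \cite{MNR} the spaces $\mathbb E^3(\kappa,\tau)$.

These proofs are local: they use a few terms of an expansion for small radii or small times. No such proof can give Theorem \ref{main} for $N\ge4$. Indeed, the cones $\{|x|=|y|\}\subset\R^m\times\R^m$ and $\{\det=0\}\subset\R^{m\times m}$ have the symmetry described above (see Choe and Hoppe \cite{CH}), so their regular parts satisfy all the local conditions. The theorem must use the absence of singularities on the whole interface. Our proof uses this in a uniform way, and we make no claim about smooth interfaces that violate the uniform ball condition.

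Cinti, D\'avila and del Pino \cite{CDP} observed that the helicoid has zero nonlocal mean curvature. The geometric form of our result includes a converse.

\begin{theorem}\label{geom}
Let $\Omega$ satisfy the uniform ball condition. Each of the following holds if and only if $\partial\Omega$ is similar to one of the sets \eqref{list}.
\begin{itemize}
\item[\rm(1)] $|\Omega\cap B_r(x)|=\frac12|B_r(x)|$ for all $x\in\partial\Omega$ and $r>0$.
\item[\rm(2)] The fractional mean curvature of order $s$ vanishes on $\partial\Omega$ for a set of orders $s$ with an accumulation point in $(0,1)$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{main} has three ingredients. First, the wave equation shows that a normal line of $\partial\Omega$, reflected where it meets $\partial\Omega$ again, is another normal line. Second, the large time behavior of $u$ shows that an interface other than a hyperplane is asymptotically dense in $\R^N$. Third, we go to infinity along normal lines, or along the affine fibers of the Gauss map, and find that the interface is arranged there in nearly parallel sheets. This yields an exact period. A second use of the large time analysis then identifies the helicoid.

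Section 2 collects the tools. Theorems \ref{main} and \ref{geom} are proved in Sections 3 and 4. Two propositions stated in Section 2 are proved in the Appendices.

\section{Preliminaries}

Put $n=N-1$, $M=\partial\Omega$, $f=\mathcal X_\Omega-\mathcal X_{\R^N\setminus\Omega}$ and $U=e^{t\Delta}f=1-2u$. Letting $t\to0$ in \eqref{const} gives $k=1/2$. We call $M$ \emph{balanced} if the uniform ball condition holds and $U=0$ on $M\times(0,\infty)$. Since the Laplace transform is injective, the latter condition means that the spherical means of $f$ about points of $M$ vanish. Thus the convolution of $f$ with any integrable radial function vanishes on $M$. Moreover $M$ is minimal \cite{MPS,CSU}.

Let $M$ be balanced. The maximum principle gives $fU>0$ off $M$, and comparison in the touching balls gives $|\nabla U(\cdot,1)|\ge c>0$ on $M$. Also, $U$ is entire in $x$, with
\[
|U(x+iy,t)|\le e^{|y|^2/4t}.
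\]
So $M=\{U(\cdot,1)=0\}$ is real analytic, with uniform bounds. We shall use two consequences repeatedly.
\begin{itemize}
\item \emph{Compactness.} If $\dist(x_i,M)$ is bounded, a subsequence of $M-x_i$ converges smoothly on compact sets to a balanced hypersurface.
\item \emph{Continuation.} A connected analytic submanifold lies in $M$ as soon as an open part of it does.
\end{itemize}

We write $\nu$ for a unit normal, $A$ for the second fundamental form, and $v^T$ for the tangential part of a vector $v$. We put $R=|x|$ and $\hat x=x/R$. The phrase ``in a cone'' refers to the part far from the origin of an open convex cone, and we pass to smaller cones without notice.

A \emph{chord} is a triple $(y,\xi,s)$, where $y\in M$, $\xi$ is a unit normal at $y$, $s>0$, and $x=y+s\xi\in M$. It is \emph{transversal} if $\xi\cdot\nu(x)\ne0$. It is \emph{regular} if
\[
J=\det(I+s\,d\nu_y)\ne0,\qquad\text{where }\nu(y)=\xi,
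\]
that is, if $x$ is not a focal point. In that case the length of the nearby normal segments is an analytic function $d$ near $x$, with $\nabla d(x)=\xi$. Set
\[
\xi'=\xi-2(\xi\cdot\nu(x))\nu(x),\qquad y'=x-s\xi'.
\]
Part (1) of the next lemma is the cancellation of singularities at mirror points, familiar from the spherical Radon transform \cite{AQ,LQ}.

\begin{lemma}\label{mirror}
Let $M$ be balanced.
\begin{itemize}
\item[\rm(1)] If $(y,\xi,s)$ is a transversal chord, then $(y',\xi',s)$ is a chord.
\item[\rm(2)] A regular chord is transversal. Its reflection $(y',\xi',s)$ is regular, $|J'|=|J|$, and $d'=d$ on $M$ near $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The solution of the wave equation with Cauchy data $(f,0)$ vanishes on $M\times\R$. Its wave front set consists exactly of the bicharacteristics issuing from the conormal bundle of $M$. For the Dirichlet problem, a singularity that hits the boundary transversally is reflected \cite[Theorem 24.2.1]{Ho}. Following the reflected bicharacteristic back to time zero in free space gives (1).

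Let the chord be regular and transversal. Applying (1) at all $z\in M$ near $x$ gives a smooth family $z=y'(z)+d(z)\xi'(z)$. The differential of the normal exponential map at $(y',s)$ therefore has both $T_xM$ and $\xi'$ in its range. Hence $J'\ne0$, and $d'=d$ on $M$.

To compare $J$ and $J'$, take cutoffs $\chi$ and $\varphi$ supported near $x$ and $s$. Then
\[
\int_M\chi(z)\int_{\R^N}f(p)\,\varphi(|z-p|)\,e^{i\lambda(|z-p|-d(z))}\,dp\,dS_z=0.
\]
Repeated radial integration by parts turns the inner integral into one over $p\in M$, up to $O(\lambda^{-\infty})$. On $M\times M$ the phase is stationary only if $(z-p)/|z-p|$ is normal at $p$ and has tangential part $\nabla_Md$ at $z$. This means that $p=y(z)$ or $p=y'(z)$. The Hessians in $p$ there have determinants $d^{-n}J$ and $d^{-n}J'$. The leading term as $\lambda\to\infty$ gives
\[
\int_M\chi\,\varphi(d)\,d^{n/2}\big(c_1|J|^{-1/2}+c_2|J'|^{-1/2}\big)\,dS=0,\qquad |c_1|=|c_2|=1.
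\]
As $\chi$ is arbitrary, $|J|=|J'|$.

Finally, suppose a regular chord is tangent at $x$. If $\nabla d$ were tangent to $M$ everywhere near $x$, the whole line would lie in $M$, although it is normal at $y$. So there are transversal chords ending at points $z\to x$. For them $(y'(z),\xi'(z))\to(y,\xi)$ and $y'(z)\ne y(z)$. This contradicts the local injectivity of the normal exponential map.
\end{proof}

Part (2) implies \emph{constancy of crossings}: in a connected family of normal segments that end on $M$ and contain no focal points, all segments meet $M$ equally often.

Limits of connected interfaces may be disconnected. The next two lemmas deal with this.

\begin{lemma}\label{generate}
Let $M_0$ be a component of a balanced hypersurface $M$, and suppose $M_0$ is not a hyperplane. Then some union $M^*\supset M_0$ of components is balanced and has the following property: for every group $\Gamma$ of translations,
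\begin{equation}\label{gen}
M_0+\Gamma\subset M^*\quad\Longrightarrow\quad M^*+\Gamma=M^*.
\end{equation}
\end{lemma}

\begin{proof}
Call a union of components \emph{saturated} if it contains $y'$ whenever it contains both ends of a transversal chord. Let $M^*$ be the smallest saturated union containing $M_0$. Each component separates $\R^N$, so there is a function $g$, locally constant off $M^*$, with the same jumps across $M^*$ as $f$. On $M^*$ define $g$ to be the average of its two limits.

Let $m_g(x,s)$ be the spherical mean of $g$, viewed on $M^*\times(0,\infty)$. By \cite[Section 8.5]{Ho}, its analytic wave front set consists of multiples of $(\xi^T,-1)$ coming from chords with $y\in M^*$. But $m_g=-m_{f-g}$, so the same covectors must come from chords with $y\notin M^*$. Two different chords giving the same covector are transversal and are reflections of each other. Saturation excludes this, so $m_g$ is analytic. It equals $g(x)$ for small $s$, and hence for all $s$.

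Thus $e^{t\Delta}g=g$ on $M^*$. The measure $\nabla g$ has bounded mass on unit balls, so $|\nabla e^{t\Delta}g|\le C$ and $|\nabla^2e^{t\Delta}g|\le Ct^{-1/2}$ for $t\ge1$. Along a sequence $t\to\infty$ we obtain an affine function equal to $g$ on $M^*$. It is constant on $M_0$, hence constant. After subtracting this constant, $g=\pm1$. So $M^*$ is balanced.

For \eqref{gen}, consider the union of those components $\Sigma$ of $M^*$ with $\Sigma+\Gamma\subset M^*$. For a transversal chord with both ends in this union, Lemma \ref{mirror} gives $y'+\Gamma\subset M^*$. The same holds for nearby chords, and $y\mapsto y'$ is a local diffeomorphism because reflection is an involution. By continuation the union is saturated, so it is $M^*$.
\end{proof}

\begin{lemma}\label{alone}
A balanced hypersurface that contains a helicoid cylinder coincides with it.
\end{lemma}

\begin{proof}
Use polar coordinates $(\rho,\theta)$ in the $x_1x_2$-plane. On each side of $\mathcal H\times\R^{N-3}$, the function $x_3-\theta$ has a bounded branch. Put $\varphi=x_3-\theta+g(\rho)$ for $\rho>r_0$, where
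\[
\frac{\rho g'}{\sqrt{1+\rho^{-2}+g'^2}}=\frac{r_0}{\log(e+\rho)}.
\]
Then $g\to\infty$ as $\rho\to\infty$. Since the right side decreases, $\operatorname{div}(\nabla\varphi/|\nabla\varphi|)<0$.

Any other component lies in $\{\rho\ge2r_0\}$, and a minimizing sequence for $\varphi$ on it has bounded $\rho$. The screw motions and the translations along $\R^{N-3}$ preserve $\varphi$. So by compactness $\varphi$ attains a minimum on some minimal hypersurface $\Sigma$. At that point $0\le\Delta_\Sigma\varphi=|\nabla\varphi|\operatorname{div}(\nabla\varphi/|\nabla\varphi|)$, a contradiction.
\end{proof}

Fix $x\in M$ and $\rho>0$. By a \emph{sheet} in $B_\rho(x)$ we mean a graph contained in $M$, over the disc of radius $\rho$ in $T_xM$, of a function $g$ with $|\nabla g|+\rho|\nabla^2g|\le1/10$.

\begin{lemma}\label{caps}
Let $M$ be balanced, let $x$ lie on a sheet $\Sigma_0$ in $B_\rho(x)$, and let $r<\rho$.
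\begin{itemize}
\item[\rm(1)] $B_r(x)$ meets $M\setminus\Sigma_0$ on both sides of $\Sigma_0$ or on neither.
\item[\rm(2)] Suppose $M\cap B_\rho(x)$ is covered by disjoint sheets $\Sigma_j$, numbered by height. Then for each $j\ge0$, the part of $\partial B_r(x)$ above $\Sigma_j$ and the part below $\Sigma_{-j}$ have equal areas.
\end{itemize}
\end{lemma}

\begin{proof}
On a sheet that meets $B_\rho(x)$, the squared distance to $x$ is strictly convex in the graph coordinates. So the area which the sheet cuts off from $\partial B_r(x)$ vanishes until the sphere reaches the sheet, and is positive and analytic in $r$ afterwards. Since $\Sigma_0$ bisects small spheres, it bisects all spheres with $r<\rho$. Together with $\int_{B_r(x)}f=0$, this gives (1).

In (2), call the two areas $a_j$ and $a_{-j}$. Then $\sum_{j\ge1}(-1)^j(a_j-a_{-j})=0$. Suppose $a_i\equiv a_{-i}$ for $i<j$. Just beyond the first radius at which the sphere reaches $\Sigma_j\cup\Sigma_{-j}$, the sum reduces to $\pm(a_j-a_{-j})$. So both sheets are reached at once, and $a_j\equiv a_{-j}$ by analyticity.
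\end{proof}

The following proposition contains the large time analysis. We state it for complex data, which will be needed in the periodic case.

\begin{proposition}\label{large}
Let $\omega:\R^m\to\C$ be measurable with $|\omega|=1$, and let $\Phi$ be a bounded complex solution of the heat equation in $\R^m\times(0,\infty)$. Assume that for some $c,C>0$:
\begin{itemize}
\item[\rm(i)] $\bar\omega\Phi$ is real, $\bar\omega\Phi\ge-Ce^{-ct}$, and $|\Phi-e^{t\Delta}\omega|\le Ce^{-ct}$;
\item[\rm(ii)] $\Phi$ vanishes on every piece of hypersurface on whose two sides $\omega$ has opposite limits;
\item[\rm(iii)] for a sequence $R_i\to\infty$, the ball $B_{R_i}(0)$ contains a ball of radius $cR_i$ on which $\osc\omega\le1/2$.
\end{itemize}
Then $\omega=G/|G|$ almost everywhere, for a complex harmonic polynomial $G$. Moreover, either $\deg G\le1$, or $G$ and $\nabla G$ have a common real zero.
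\end{proposition}

\begin{corollary}\label{dense}
If $M$ is balanced and is not a hyperplane, then $\dist(x,M)=o(|x|)$ as $|x|\to\infty$.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{large} applies to $\omega=f$ and $\Phi=U$. Since $fG\ge0$, the strong maximum principle and Hopf's lemma show that $\{G=0\}=M$ and $\nabla G\ne0$ on $M$. So $G$ is affine.
\end{proof}

\begin{proposition}\label{linear}
Let $M$ be balanced, and suppose $M=\{\psi\in\Z\}$ in a cone. Suppose that $R^{-1}\psi(R\,\cdot)$ converges in $C^2_{\rm loc}$ as $R\to\infty$ to a function $b$ with $\nabla b\ne0$. Then $b$ is linear.
\end{proposition}

\section{Proof of Theorem \ref{main}}

The sets \eqref{list} are balanced by symmetry. Conversely, let $M$ be balanced. If all its components are hyperplanes, they are parallel, and $f$ is a function of one variable which is odd about each jump. This gives the first two sets in \eqref{list}.

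It remains to prove that any other balanced $M$ is a helicoid cylinder. We use induction on $N$. For $N=2$ there is nothing to prove, since $M$ is minimal. Let $N\ge3$. Lemmas \ref{generate} and \ref{alone} and the induction hypothesis give:
\begin{itemize}
\item[(I)] If a balanced hypersurface in $\R^N$ has a nonflat component that is invariant under all translations in some direction, then it is a helicoid cylinder.
\end{itemize}

Let $r\ge1$ be the largest rank of $A$ on $M$, and let $M_0$ be a component on which it is attained. By Lemma \ref{alone} we may replace $M$ by the hypersurface $M^*$ of Lemma \ref{generate}. So we assume \eqref{gen} with $M^*=M$. Our goal is the following property.
\begin{itemize}
\item[(P)] There is a vector $P\ne0$ with $M+P=M$. In some cone, as $R\to\infty$, we have $\nu\to\pm P/|P|$ and $|A|=O(R^{-2})$, and the distance between adjacent sheets tends to $|P|/2$.
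\end{itemize}
Subsection \ref{s:per} shows that (P) suffices. Subsection \ref{s:nondeg} treats the case $r=n$, and subsections \ref{s:hyp} and \ref{s:codim} the case $r<n$.

\subsection{Proving that property (P) characterizes the helicoid cylinder}\label{s:per}

Normalize $P=2\pi e_N$ and write $x=(x',x_N)$. We have $f(\cdot+P)=\pm f$, and the spacing in the cone shows that the sign is $+$. Choose a smooth radial multiplier $\chi$, equal to 1 on $\{|\xi|\le3/2\}$ and supported in $\{|\xi|<2\}$. Then
\[
\phi=\chi(D)f=\phi_0(x')+\re\big(\phi_1(x')e^{ix_N}\big),
\]
where $\phi_0,\phi_1$ are bounded entire functions of exponential type. Both $\phi$ and $\Delta\phi$ vanish on $M$.

We first show that $\phi_0=0$. Over a cone in $\R^n$, $M$ consists of the graphs
\[
x_N=\alpha(x')\pm\arccos\beta(x')\pmod{2\pi},
\]
where $\beta$ and $\nabla\alpha$ tend to zero at infinity with all derivatives. Over this cone,
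\[
\phi=v\,(\cos(x_N-\alpha)-\beta),\qquad \Delta\phi=\tilde v\,(\cos(x_N-\alpha)-\beta)
\]
for functions $v,\tilde v$ of $x'$. Locally at infinity, $f$ tends to a square wave. Hence $|v|\to4/\pi$ and $\tilde v/v\to-1$, and the derivatives of $v$ and $\tilde v$ tend to zero. Averaging in $x_N$ gives $\Delta(\beta v)=\beta\tilde v$, that is,
\begin{equation}\label{beta}
\Delta\beta+o(1)\cdot\nabla\beta+(1+o(1))\beta=0.
\end{equation}
Subtracting the minimal surface equations of the two graphs gives
\[
|\Delta\beta|\le o(1)\big(|\nabla\beta|+|\nabla^2\beta|\big).
\]
These two relations and the interior estimates for \eqref{beta} yield $|\beta(x')|\le o(1)\sup_{B_1(x')}|\beta|$. Iterating $c|x'|$ times, we see that $\phi_0=-\beta v$ decays faster than every exponential in a cone. An entire function of exponential type with such decay along a ray vanishes on that ray. So $\phi_0\equiv0$, and $\beta=0$ in the cone.

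Let $\mathcal D$ be the largest open set to which $\phi_1/\bar\phi_1$ extends analytically. Near a generic point of a hypersurface of zeros, $\phi_1$ is a power of a real defining function times a nonvanishing function. So the complement of $\mathcal D$ has dimension at most $n-2$, and $\mathcal D$ is connected. The set
\[
\widetilde M=\{x: x'\in\mathcal D,\ e^{2ix_N}\phi_1/\bar\phi_1=-1\}
\]
is a covering of $\mathcal D$ and agrees with $M$ over the cone. Hence $\widetilde M\subset M$. Any further part of $M$ over $\mathcal D$ would lie over $\{\phi_1=0\}$. It would then contain a vertical line crossing $\widetilde M$ transversally, which is impossible. Therefore
\[
f=\sign\re\big(\omega(x')e^{ix_N}\big),\qquad |\omega|=1,
\]
with $\omega$ continuous on $\mathcal D$.

Only odd frequencies occur in the Fourier series of $f$ in $x_N$. Thus, with $\Phi=e^{t\Delta}\chi(D',1)\omega$,
\[
U=\frac4\pi e^{-t}\re\big(e^{ix_N}e^{t\Delta}\omega\big)+O(e^{-9t}),\qquad
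\chi(D)U=\frac4\pi e^{-t}\re\big(e^{ix_N}\Phi\big).
\]
We check the hypotheses of Proposition \ref{large}. The function $\bar\omega\Phi$ is real because $\chi(D)U=0$ on $M$. We have $\Phi-e^{t\Delta}\omega=O(e^{-ct})$ because $\chi(\xi',1)=1$ near $\xi'=0$. The lower bound in (i) follows from $fU\ge0$. Condition (ii) is vacuous. Finally, $\nabla^2\alpha=O(|x'|^{-2})$ and $\nabla\alpha\to0$ give $\nabla\alpha=O(|x'|^{-1})$, which implies (iii).

So $\omega=G/|G|$ with $G$ harmonic. The function $h=\re(Ge^{ix_N})$ satisfies $\Delta h=-h$ and $fh\ge0$. By the strong maximum principle and Hopf's lemma, $M=\{h=0\}$ and $\nabla h\ne0$ on $M$. Hence $G$ is affine. Then $M$ is the product of $\R^{N-3}$ with a nonflat ruled minimal surface in $\R^3$, which is a helicoid by Catalan's theorem.

\subsection{Proving that (P) holds when the Gauss map has full rank}\label{s:nondeg}

Let $r=n$, and let $\y(\xi)\in M_0$ be a local inverse of the Gauss map. For large $s$, the map $(\xi,s)\mapsto\y(\xi)+s\xi$ is a diffeomorphism onto a set containing a cone $\mathcal K$. Every $x\in M\cap\mathcal K$ is thus the end of a regular chord $(y,\xi,s)$, with $s=R+O(1)$ and $\xi=\hat x+O(1/R)$.

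\medskip\noindent\emph{Step 1: curvature estimates.}
Lemma \ref{mirror} gives $|J'|=|J|\ge cs^n$. Since $A$ is bounded, each of the $n$ factors $1+s\kappa_i'$ of $J'$ is at least $cs$ in modulus. Hence
\[
\nabla^2d=\frac{I-\xi\otimes\xi}{s}+O(R^{-2}),\qquad
\nabla^2d'=\frac{I-\xi'\otimes\xi'}{s}+O(R^{-2}).
\]
Differentiating $d=d'$ twice along $M$ gives
\[
2(\xi\cdot\nu)A=\nabla^2d'-\nabla^2d=O(R^{-2})\quad\text{on }T_xM.
\]
Now $\nabla^2d\,\xi=\nabla^2d'\,\xi'=0$ and $\xi^T=\xi-(\xi\cdot\nu)\nu=\xi'+(\xi\cdot\nu)\nu$. So for unit $v\in T_xM$,
\[
2A(v,\xi^T)=(\nabla^2d+\nabla^2d')(v,\nu)=O(R^{-2}).
\]
Moreover $2s|\xi\cdot\nu|=|y-y'|\ge c$, by the injectivity of $(\xi,s)\mapsto\y(\xi)+s\xi$. Altogether, in $\mathcal K$,
\begin{equation}\label{curv}
|A|\le \frac CR,\qquad |A\hat x^T|\le\frac C{R^2},\qquad |\hat x\cdot\nu|\,|A|\le\frac C{R^2}.
\end{equation}

By the first bound and embeddedness, Lemma \ref{caps}(2) applies in $B_{cR}(x)$. By Corollary \ref{dense}, there are adjacent sheets on both sides of $x$. They lie at the same distance $\delta(x)$, with $r_0\le\delta=o(R)$. Let $x_\pm$ be their points nearest to $x$, and orient nearby sheets alike. Then $\nabla_M\delta=\mp\nu(x_\pm)^T$. Hence
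\begin{equation}\label{mid}
\nu(x)\text{ is the midpoint of the great arc from }\nu(x_-)\text{ to }\nu(x_+).
\end{equation}
This arc has length $2\vartheta(x)$, where $\sin\vartheta=|\nabla_M\delta|$.

The difference of two adjacent minimal graphs is a positive solution of a linear elliptic equation. The Harnack and gradient estimates give $\vartheta\le C\delta/R$. Also $\delta((x_+)_-)\le\delta(x_+)\le\delta(x)$, so $\delta$ changes by at most $C\delta\sup\vartheta$ from $x$ to $x_+$. It follows that on $B_{\eta R}(x)$, for small $\eta$, the values of $\delta$ are comparable and the normals differ by $O(\eta)$.

\medskip\noindent\emph{Step 2: in some cone, $|\hat x\cdot\nu|\ge c$.}
Consider the flow $\dot x=x^T/|x^T|$ on $M$. As long as $x\in\mathcal K$ and $|\hat x\cdot\nu|\le1/2$, \eqref{curv} gives
\[
|\dot\nu|\le CR^{-2},\qquad \Big|\frac d{dt}(x\cdot\nu)\Big|\le CR^{-1},\qquad \Big|\frac{d\hat x}{dt}\Big|=\frac{|x\cdot\nu|}{R^2}.
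\]
Start from a distant point $x$ well inside $\mathcal K$, with $|\hat x\cdot\nu|$ small. Then the trajectory stays in $\mathcal K$, its normal changes by $O(1/|x|)$, and its direction tends to a limit $\theta(x)$ with
\begin{equation}\label{drift}
|\theta(x)-\hat x|\le2|\hat x\cdot\nu(x)|+O(1/|x|).
\end{equation}

If the claim fails in a given smaller cone, there are $x_i\in M$ tending to infinity with $\hat x_i\to\theta_0$ and $\nu(x_i)\to e\perp\theta_0$. Fix a small $\eta>0$. We show that $|\hat z\cdot\nu|\ge\eta/8$ for all distant $z\in M$ with $|\hat z-\theta_0-\eta e|<\eta/8$.

Otherwise, \eqref{drift} gives distant points $z$ and $x=x_i$ with $|\theta(z)-\theta(x)-\eta e|\le\eta/2$. Join the points of norm $R$ on their trajectories by a segment. For large $R$ this segment has length at least $\eta R/3$ and makes an angle less than $\pi/4$ with $e$. The sheets near it are almost orthogonal to $e$. So all its crossings with $M$ are transversal, and since both ends stay on $M$, their number does not depend on $R$. But that number tends to infinity by Corollary \ref{dense}. This proves the claim.

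From now on we work in this cone. There $|A|\le CR^{-2}$ by \eqref{curv}, and we orient the sheets by $x\cdot\nu>0$.

\medskip\noindent\emph{Step 3: $\delta$ and $\nu$ converge at infinity.}
Given $x_0$, put $x_{j+1}=(x_j)_+$ for $0\le j<l$, where $l$ is of order $\eta R/\delta$. The point $(x_j)_-$ is within $C\delta\,\vartheta(x_{j-1})$ of $x_{j-1}$ on the same sheet. So the normals at these two points differ by $O(\delta R^{-2})\,\vartheta(x_{j-1})$.

Consider the spherical polygon $\nu(x_0),\dots,\nu(x_l)$. By \eqref{mid}, consecutive sides have ratio $1+O(\delta R^{-2})$, and its turning angles are $O(\delta R^{-2})$. Its length is $O(\eta)$. Therefore
\[
\vartheta(x_j)=\vartheta(x_0)(1+O(1/R)),\qquad
\angle\big(\nu(x_0),\nu(x_l)\big)=l\,\vartheta(x_0)+O(1/R).
\]
If $x_0$ moves a distance $cR$ on its sheet, then $x_l$ also stays on one sheet, and both normals change by $O(1/R)$. Hence $\vartheta(x_0)$ changes by $O(1/(lR))$. On balls of radius $cR$ we thus have
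\[
\osc\vartheta\le CR^{-2}\sup\delta,\qquad \osc\delta+\osc\nu\le CR\sup\vartheta+CR^{-1},
\]
where the second estimate follows from Step 1 and $\delta\ge r_0$.

We sum these estimates over dyadic scales, using $\vartheta\to0$. Since $\delta\le R$, the first gives $\vartheta=O(1/R)$. The second then gives $\delta=O(\log R)$, and the first now gives
\begin{equation}\label{angle}
\vartheta=O(R^{-2}\log R).
\end{equation}
By the second estimate again, $\delta\to\delta_\infty\ge r_0$ and $\nu\to e$ for a fixed unit vector $e$.

\medskip\noindent\emph{Step 4: the period.}
Fix a direction $\xi$ in the cone, so that $\xi\cdot e>0$. Let $y=\y(\xi)$ and $j\in\Z$. Take a long chord $(y,\xi,s_1)$, ending at $x_1$, and reflect it. The reflected line meets the $j$-th sheet below $x_1$ (above, if $j<0$) at a point $x_2=y'+s_2\xi'$. Reflecting this chord gives a point $y''\in M$, with
\[
y''-y=s_1(\xi-\xi'')+(s_2-s_1)(\xi'-\xi'').
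\]
Let $s_1\to\infty$. By \eqref{angle}, $\nu(x_1)-\nu(x_2)=o(1/s_1)$, so the first term tends to zero. The second tends to $-2j\delta_\infty e$. Thus $y+\Z P\subset M$, where $P=2\delta_\infty e$. This holds for an open set of $y\in M_0$. Continuation and \eqref{gen} give $M+P=M$, and (P) follows.

\subsection{Proving that the fibers of the Gauss map cannot sweep out a hypersurface at infinity}\label{s:hyp}

Now let $r<n$. We use the Gauss parametrization \cite{DG}. Near a point of $M_0$ where $A$ has rank $r$, the Gauss image is an analytic submanifold $X\subset S^n$ of dimension $r$, and $x\cdot\nu=\gamma(\nu)$ for a function $\gamma$ on $X$. Put
\[
\y(\xi)=\gamma(\xi)\xi+\nabla_X\gamma(\xi),\qquad L_\xi=(\R\xi\oplus T_\xi X)^\perp.
\]
The fiber of the Gauss map over $\xi$ is open in $\y(\xi)+L_\xi$. By continuation, the whole set
\[
[X,\gamma]=\{\y(\xi)+w:\xi\in X,\ w\in L_\xi\}
\]
lies in $M_0$, with normal $\xi$ at $\y(\xi)+w$.

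The pairs $(\xi,w)$ form a manifold of dimension $n$. Let $n-q$ be the largest rank of the map $(\xi,w)\mapsto w$. Near a generic pair its image is an analytic submanifold $\mathcal C$ of dimension $n-q$, which we take invariant under dilations. Since $\xi\cdot dw=0$, counting dimensions shows that these pairs form an open part of the unit normal bundle of $\mathcal C$.

In this subsection we exclude $q=0$. In that case $\mathcal C$ is a hypersurface whose Gauss map has rank $r$. The corresponding part $\Sigma_0$ of $[X,\gamma]$ satisfies $R^{-1}\Sigma_0\to\mathcal C$ smoothly as $R\to\infty$.

\medskip\noindent\emph{Step 1: the adjacent sheet.}
For $y\in\Sigma_0$ in a smaller cone, let $\delta(y)=\dist(y,M\setminus\Sigma_0)$. By Corollary \ref{dense}, $r_0\le\delta(y)=o(|y|)$. Let $g(y)$ be the least $s>0$ with $y+s\nu(y)\in M$. Where $g<c|y|$, this chord is regular, and so $g$ is analytic. Its end $x$ has only one foot on $\Sigma_0$ within distance $c|y|$. Hence $y'\notin\Sigma_0$, and
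\[
2g\,|\nu(y)\cdot\nu(x)|=|y-y'|\ge\delta(y).
\]
This gives $|\nabla g|\le Cg/\delta$. By Lemma \ref{caps}(1), each $y$ is within $2\delta(y)$ of a point at which $g\le\delta(y)$. Consequently, in regions where the values of $\delta$ are comparable,
\begin{equation}\label{lip}
\delta\le g\le C\delta,\qquad |\nabla g|\le C.
\end{equation}

Let $\varrho(y)$ be the largest radius, at most $c|y|$, such that $\delta(y)/2\le\delta\le2\delta(y)$ on $\Sigma_0\cap B_{\varrho(y)}(y)$. Then $\varrho\ge\delta/2$. We claim that $\varrho(y)\ge c'|y|$.

If not, the usual point selection argument gives $y_i$ and $K_i\to\infty$ with the following properties: the radii $\varrho_i=\varrho(y_i)$ satisfy $K_i\varrho_i=o(|y_i|)$, and $\varrho\ge\varrho_i/2$ on $B_{K_i\varrho_i}(y_i)$. Rescale about $y_i$ by $1/\varrho_i$, so that $\Sigma_0$ tends to a hyperplane. On each compact set, $\delta$ is comparable to $\delta(y_i)$ and \eqref{lip} holds. Both $g$ and $0$ solve the minimal graph equation over $\Sigma_0$. By interior estimates, a subsequence of $g/\delta(y_i)$ converges smoothly to a positive function on $\R^n$.

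If $\delta(y_i)/\varrho_i\to0$, the limit is harmonic. Otherwise a multiple of it solves the minimal surface equation. In both cases it is constant, since positive entire minimal graphs are constant \cite{BDM}. By Lemma \ref{caps}(1), $\delta$ is the distance to the graph of $g$. So $\delta/\delta(y_i)\to1$ on $B_{2\varrho_i}(y_i)$, contrary to the definition of $\varrho_i$.

Thus \eqref{lip} holds throughout a cone. Since $g=o(R)$, interior estimates show that the graph $\Sigma_1$ of $g$ also satisfies $R^{-1}\Sigma_1\to\mathcal C$ smoothly.

\medskip\noindent\emph{Step 2: an arithmetic progression of sheets.}
At a distant point $x\in\Sigma_1$, the form $A$ has rank at least $r$, hence exactly $r$. Its kernel is close to the corresponding kernel for $\mathcal C$, which contains the radial direction. So the fiber of the Gauss map through $x$ contains a half-line with direction close to $\hat x$. This half-line stays in the cone, and hence in $\Sigma_1$. The normal is constant along it and tends to a normal of $\mathcal C$. Therefore $\nu(x)\in X$.

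After shrinking $X$ and the cone, we conclude that $\Sigma_1$ is part of $[X,\gamma+\tau]$ for an analytic function $\tau$. Here $\tau>0$, since it is the limit of $\delta$ along rays. We repeat the argument starting from $\Sigma_1$, and so on. By Lemma \ref{caps}(1), the increment is the same $\tau$ each time. By continuation, $[X,\gamma+j\tau]\subset M$ for all $j\ge0$.

Define a function $\psi$ in a cone by
\[
x=\y(\xi)+w+\psi(x)\big(\tau\xi+\nabla_X\tau\big),\qquad 0<\psi<c|w|.
\]
This is possible because $q=0$ and $\tau>0$. The sheets $\{\psi=j\}$ and $\{\psi=j+1\}$ lie in $M$ and are adjacent somewhere. By constancy of crossings they are adjacent everywhere. So $M=\{\psi\in\Z\}$ in a cone.

The functions $R^{-1}\psi(R\,\cdot)$ converge smoothly to the function $b$ defined by the same formula without the term $\y(\xi)$. By Proposition \ref{linear}, $b$ is linear. But $b$ extends analytically across $\mathcal C$ and vanishes there. So $\mathcal C$ is flat, which contradicts $r\ge1$.

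\subsection{Proving that (P) holds in the remaining case}\label{s:codim}

Let $q\ge1$. For $p\in\mathcal C$ with $|p|=1$, let $E_p$ be the normal space of $\mathcal C$, of dimension $q+1$. We trivialize these spaces analytically near a point $p_0$. We write points near $\mathcal C$ as $x=p/\varepsilon+z$ with $z\in E_p$, and put
\[
M_{p,\varepsilon}=\{z\in E_p: p/\varepsilon+z\in M\}.
\]

\medskip\noindent\emph{Step 1: the limit as $\varepsilon\to0$.}
Consider a point $\tilde p/\tilde\varepsilon+\y(\xi)$ of $[X,\gamma]$. Its coordinates $(p,\varepsilon,z)$ are found by projecting $\tilde p+\tilde\varepsilon\y(\xi)$ onto $\mathcal C$. So they are analytic in $(\tilde p,\tilde\varepsilon,\xi)$, including at $\tilde\varepsilon=0$. There $p=\tilde p$, and $z$ is the projection of $\y(\xi)$ onto $E_p$. This projection is an immersion of an open part of the unit sphere of $E_p$, because the bound $|d\nu|\le C|dx|$ passes to the limit. Thus a piece of $M_{p,\varepsilon}$ depends analytically on $(p,\varepsilon)$ near $(p_0,0)$. At $\varepsilon=0$ it is a hypersurface of $E_p$ with nondegenerate Gauss map.

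If $(p_i,\varepsilon_i)\to(p,0)$, any limit of $M-p_i/\varepsilon_i$ contains the product of this piece with $T_p\mathcal C$. By (I), $q=2$ and the limit is $T_p\mathcal C\times H_p$, where $H_p\subset E_p$ is a helicoid. The piece determines $H_p$, so no subsequence is needed. Let $P(p)$ be the vector along the axis of $H_p$ that corresponds to one full turn.

\medskip\noindent\emph{Step 2: analyticity along the whole helicoid.}
We claim that $M_{p,\varepsilon}$ depends analytically on $(p,\varepsilon)$ at $(p_0,0)$ near \emph{every} point of $H_{p_0}$. We use the following case of the cross theorem of Siciak and Zahariuta \cite{JP}. Let $D_1,D_2$ be polydiscs, let $K\subset D_1$ be a closed real box of full real dimension, and let $O\subset D_2$ be an open ball. Then a separately holomorphic function on $(K\times D_2)\cup(D_1\times O)$ extends holomorphically to a neighborhood of this set.

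The entire functions $z\mapsto U(p/\varepsilon+z,1)$ depend continuously on $(p,\varepsilon)$ up to $\varepsilon=0$. So near a point of $H_{p_0}$, the surfaces $M_{p,\varepsilon}$ are graphs of functions holomorphic in a fixed bidisc $D_2$, for $(p,\varepsilon)$ in a small box $K\subset\{\varepsilon\ge0\}$ containing $(p_0,0)$. If the claim holds at one real point of $D_2$, the cross theorem gives it at all of them. Since $H_{p_0}$ is connected, the claim follows from Step 1.

\medskip\noindent\emph{Step 3: an arithmetic progression.}
On the unit normal bundle of $\mathcal C$, the map $(p,\xi)\mapsto\xi$ has rank at most $r$. Equality holds for generic unit vectors $\xi\in E_{p_0}$. Let $z'\in H_{p_0}$ have such a normal, and let $X'$ be the local image of the map there.

Consider the part of $M_0$ given by Step 2 near $z'$. Its normal $\nu$ is analytic up to $\varepsilon=0$, where it is the normal of $H_p$. From $\nu\cdot\partial_\varepsilon x=0$ we get $\nu\cdot p=O(\varepsilon^2)$. So $x\cdot\nu$ is also analytic, and equals $z\cdot\nu$ at $\varepsilon=0$. The map $(\nu,x\cdot\nu)$ has rank at most $r$, and its restriction to $\varepsilon=0$ has rank $r$. By the rank theorem, the map and its restriction have the same local image.

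Hence this part of $M_0$ lies in $[X',\gamma']$, where $\gamma'(\xi)$, for $\xi\in E_p$, is the support function of $H_p$ near $z'$. The same argument at $z'+jP(p_0)$ gives
\begin{equation}\label{prog}
[X',\gamma'+j\tau]\subset M_0\quad(j\in\Z),\qquad \tau(\xi)=P(p)\cdot\xi\ \text{ for }\xi\in E_p.
\end{equation}

We now choose $z'$. Let $z_0\in H_{p_0}$ be a generic point of the piece in Step 1, with normal $\xi_0$. Choose the sign of $P$ so that $\xi_0\cdot P(p_0)>0$. On a helicoid, a normal line is everywhere orthogonal to the Killing field of the screw motions. So at the end of a chord, $\xi^T$ points along the ruling, and the reflected chord is obtained by the half-turn about that ruling. The successive distant chords from $z_0$ therefore have reflected feet
\begin{equation}\label{feet}
z'+jP(p_0)+o(1),\qquad j\to\infty,
\end{equation}
for a fixed $z'\in H_{p_0}$. The normal $\xi_0'$ at $z'$ is $\xi_0$ with its axial component reversed. Since $z_0$ is generic, \eqref{prog} applies to this $z'$.

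\medskip\noindent\emph{Step 4: the sheets in a cone.}
Use the coordinates
\[
x=s\,(p/a+\zeta),\qquad \zeta\in E_p,\quad|\zeta|=1,\qquad \kappa=1/s,
\]
with $(p,\zeta)$ near $(p_0,\xi_0)$ and $0<a,\kappa<c$. Put $\y'=\gamma'\xi+\nabla_{X'}\gamma'$ and $\mathbf t=\tau\xi+\nabla_{X'}\tau$. For $\xi\in E_p$, the projection of $\mathbf t(\xi)$ onto $E_p$ is $P(p)$.

For real $b$, we look for a normal segment of length $st$ from $[X',\gamma'+sb\tau]$ to $x$. Write its parameter $w\in\mathcal C$ as $w=(s/a)\exp_p(av)$, with $v\in T_p\mathcal C$. The equation for $(v,\xi,t)$ is
\[
\zeta=\frac{\exp_p(av)-p}{a}+\kappa\,\y'(\xi)+b\,\mathbf t(\xi)+t\xi .
\]
It is analytic up to $a=\kappa=0$. There its normal component is $t\xi=\zeta-bP(p)$, and its tangential component determines $v$. So the implicit function theorem applies near the value $b_0$ with $\xi_0-b_0P(p_0)=\xi_0'$. It gives a length
\[
d'_{sb}(x)=s\,t(p,\zeta,b,a,\kappa),\qquad t(p,\zeta,b,0,0)=|\zeta-bP(p)|,
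\]
with $t$ analytic. In the same way $[X,\gamma]$ gives a length $d(x)$, where $d/s$ is analytic and equals 1 at $a=\kappa=0$. The point $x$ is focal for neither family.

Since $\xi_0'\cdot P(p_0)\ne0$, the equation $d=d'_\psi$ can be solved for $\psi$:
\begin{equation}\label{psi}
\psi(x)=s\,b(p,\zeta,a,\kappa),\qquad b(p,\zeta,0,0)=\frac{2\,\zeta\cdot P(p)}{|P(p)|^2},
\end{equation}
with $b$ analytic. The level sets of $\psi$ are connected graphs over the variables $(p,\zeta,a)$, and the rays of $d$ cross them transversally.

Fix a large $j$, and let $a$ be very small. By Step 1, \eqref{prog}, \eqref{feet} and Lemma \ref{mirror}, two adjacent sheets of $M$ are given there by $d=d'_j$ and $d=d'_{j+1}$. By continuation, the whole level sets $\{\psi=j\}$ and $\{\psi=j+1\}$ lie in $M$. By constancy of crossings along the rays of $d$, they remain adjacent. So $M=\{\psi\in\Z\}$ in a cone.

Proposition \ref{linear} gives a vector $\ell$ with $b(p,\zeta,a,0)=\ell\cdot(p/a+\zeta)$. Letting $a\to0$, we find first that $\ell\perp\mathcal C$, and then that $\ell=2P(p)/|P(p)|^2$. So $P$ is constant. By \eqref{prog} and \eqref{gen}, $M+P=M$.

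Finally, $\psi-\ell\cdot x$ is analytic in $(p,\zeta,a,\kappa)$ by \eqref{psi}. In a cone where $a$ is bounded below, this gives $\nabla\psi=\ell+O(1/R)$ and $\nabla^2\psi=O(R^{-2})$. The spacing of the sheets tends to $1/|\ell|=|P|/2$. This is (P), and the proof of Theorem \ref{main} is complete. \qed

\section{Proof of Theorem \ref{geom}}

For $x\in\partial\Omega$, put $m(x,r)=\int_{S^n}f(x+r\theta)\,d\theta$. This function is bounded, and it is $O(r)$ as $r\to0$ by the ball condition. By Theorem \ref{main}, it suffices to show that (1) and (2) are each equivalent to $m(x,\cdot)=0$ almost everywhere, for all $x\in\partial\Omega$.

For (1) this follows by differentiating in $r$. For (2), the fractional mean curvature at $x$ is, up to a nonzero factor,
\[
\mathrm{p.v.}\int_{\R^N}\frac{f(y)}{|x-y|^{N+s}}\,dy=\int_0^\infty m(x,r)\,r^{-1-s}\,dr.
\]
The right side is holomorphic in $0<\re s<1$. Under (2) it vanishes identically, and the injectivity of the Mellin transform gives $m=0$. The converse is immediate. \qed

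\section{Appendices}

\subsection{Proof of Proposition \ref{large}}

\emph{Step 1: the polynomial.}
By (iii), a subsequence of $\omega(R_i\,\cdot)$ has a nonzero weak$^*$ limit. By (i), the functions $\Phi(R_i\,\cdot,R_i^2)$ then converge on compact sets of $\C^m$ to a nonzero entire function. So for some $j$, one Taylor coefficient of order $j$ of $\Phi(\cdot,R_i^2)$ is at least $cR_i^{-j}$ in modulus. The remainder beyond order $j$ is $O(R_i^{-j-1})$ on compact sets. Divide by the largest modulus of a coefficient of order at most $j$ and pass to a subsequence. By (i), the limit is a polynomial $G\ne0$ with $\bar\omega G\ge0$.

Choose such a $G$ of least degree $l$. Write $G=gG_0$, where the real polynomial $g$ is the greatest common divisor of $\re G$ and $\im G$. Since $\bar G_0\Phi$ is real, and $\re G_0$ and $\im G_0$ are coprime, the quotient $\Phi/G_0$ is entire.

By the minimality of $l$, $g$ is a product of distinct irreducible polynomials that change sign. The complex zero set of each factor is irreducible and contains a piece of real hypersurface across which $\omega$ changes sign. By (ii), $\Phi/G_0$ vanishes on that piece, and hence on the whole complex zero set. Thus $\Phi=Gv$, with $v$ entire in $x$ and real on $\R^m$.

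\medskip\noindent\emph{Step 2: rescaling.}
Let $F$ be the homogeneous part of $G$ of degree $l$. As $R\to\infty$, we have $\omega(R\,\cdot)\to F/|F|$ almost everywhere. Hence
\[
\Phi(Rz,R^2t)\to\Phi_\infty=e^{t\Delta}(F/|F|),\qquad R^lv(Rz,R^2t)\to V=\Phi_\infty/F,
\]
locally uniformly in $\C^m\times(0,\infty)$ with all derivatives. The second limit follows from the first by Cauchy's formula on circles where $F\ne0$. The function $V$ is even in $z$. We evaluate $V$ and $\Phi_\infty$ at time $1/2$ from now on.

Let $\mu$ be the standard Gaussian measure, and let $\langle W,Z\rangle=\re\overline W(\partial)Z(0)$ be the Fischer product. For every polynomial $W$,
\begin{equation}\label{fischer}
\re\int\overline W\,\frac F{|F|}\,d\mu=\langle e^{\Delta/2}W,\Phi_\infty\rangle,
\end{equation}
as one checks on Hermite polynomials. Taking $W=F$ gives $\int|F|\,d\mu=V(0)\|F\|^2$. So $V(0)>0$. This use of the sign follows the argument of Brelot and Choquet \cite{BC} on divisors of harmonic polynomials. Write
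\[
V(z)=V(0)\big(1+Q(z)+O(|z|^4)\big),\qquad Q(z)=\tfrac12\,Sz\cdot z,
\]
with $S$ real and symmetric.

\medskip\noindent\emph{Step 3: $G$ is harmonic and weighted homogeneous.}
The heat equation reads
\[
\Delta G+2\nabla\log v\cdot\nabla G=\frac{v_t-\Delta v}{v}\,G.
\]
Take $t=R^2/2$ and $x$ in a compact set. By Step 2,
\[
\nabla\log v=a_R+R^{-2}(Sx+o(1)),\qquad \frac{v_t-\Delta v}v=R^{-2}(2\sigma+o(1)),
\]
where $a_R\to0$ does not depend on $x$, and $\sigma$ is a real constant. Letting $R\to\infty$ gives $\Delta G=0$.

Multiplying by $R^2$, we then see that $R^2a_R\cdot\nabla G$ converges. Its limit lies in the finite-dimensional space $\{a\cdot\nabla G:a\in\R^m\}$. So $(a+Sx)\cdot\nabla G=\sigma G$ for some $a$. After a translation, $Sa=0$. On polynomials, $a\cdot\nabla$ is then nilpotent and commutes with the diagonalizable operator $Sx\cdot\nabla$. Therefore
\begin{equation}\label{weight}
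Sx\cdot\nabla G=\sigma G.
\end{equation}
The same equation holds for $F$, and applying $\Delta$ to it gives $Q(\partial)F=0$.

\medskip\noindent\emph{Step 4: the signs of the weights.}
Choose orthonormal coordinates with $S=\operatorname{diag}(\sigma_1,\dots,\sigma_m)$. In \eqref{fischer} take $W=(z_j^2-1)F-z_j\partial_jF$. The left side is
\[
\int\big((z_j^2-1)|F|-z_j\partial_j|F|\big)\,d\mu=0.
\]
Up to terms of degree less than $l$, we have $e^{\Delta/2}W=z_j^2F+z_j\partial_jF$. Also $Q(\partial)(z_j^2F)=\sigma_j(F+2z_j\partial_jF)$. Hence
\[
0=\langle z_j^2F,QF\rangle+\|\partial_jF\|^2
=\sigma_j\big(\|F\|^2+2\|\partial_jF\|^2\big)+\|\partial_jF\|^2.
\]
So $\sigma_j<0$ if $F$ depends on $z_j$, and $\sigma_j=0$ otherwise.

Suppose $l\ge2$. Give $x_j$ the weight $\sigma_j$. By \eqref{weight}, all monomials of $G$ have weight $\sigma$. Looking at $F$ shows that $\sigma<0$, so $G(0)=0$. If $G$ contained a monomial $x_j$, then $\sigma_j=\sigma<0$, and $x_j$ would divide some monomial of $F$. That monomial has degree at least 2, so its weight would be less than $\sigma$. This is impossible. Hence $\nabla G(0)=0$. \qed

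\subsection{Proof of Proposition \ref{linear}}

The function $b$ is homogeneous of degree one. Apply Lemma \ref{caps}(2) at points $x_R\in M$ with $x_R/R\to x$, and pass to the limit. We find that $b-b(x)$ has a symmetric distribution on every small sphere about $x$. In particular $b$ is harmonic.

For real $\lambda$, the means of $e^{i\lambda(b-b(x))}$ over these spheres are real. By Pizzetti's formula, the functions $g_j=e^{-i\lambda b}\Delta^je^{i\lambda b}$ are real. Put $I=|\nabla b|^2$. Since
\[
g_{j+1}=\Delta g_j-\lambda^2Ig_j+2i\lambda\,\nabla b\cdot\nabla g_j,
\]
we have $\nabla b\cdot\nabla g_j=0$ for all $j$ and $\lambda$. The coefficient of $\lambda^2$ in $g_j$ is $-\Delta^{j-1}I=-2^{j-1}|\nabla^jb|^2$. The coefficient of $\lambda^4$ in $g_3$ is $3I\Delta I+2|\nabla I|^2$. So $|\nabla I|$ and all the norms $|\nabla^jb|$, $j\ge1$, are constant along each solution of $\dot x=\nabla b(x)$.

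It follows that the Taylor series of $b$ converges in a ball of fixed radius about each point of such a curve. Hence $b$ continues analytically along the curve for all time, and all the above identities persist. In particular $|\dot x|$ and $|\ddot x|=|\nabla I|/2$ are constant, and $\dddot x$ is bounded.

Homogeneity gives $x\cdot\dot x=b$ and $x\cdot\ddot x=0$. Differentiating the last identity and $\dot x\cdot\ddot x=0$ gives $x\cdot\dddot x=0$ and $\dot x\cdot\dddot x=-|\ddot x|^2$. The vector $w=x-(b/I)\dot x$ has constant length, because $|w|^2=|x|^2-b^2/I$ and $\dot b=I$. On the other hand,
\[
w\cdot\dddot x=\frac bI\,|\ddot x|^2.
\]
The left side is bounded, while $b\to\infty$. So $\ddot x=0$. Thus $\nabla I=0$ everywhere, and $2|\nabla^2b|^2=\Delta I=0$. \qed

\end{document}
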